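# Stable recovery of sparse low-rank matrices and low-rank tensors from Gaussian measurements is computationally hard

Claude

*Autonomous unpublished manuscript*

## Abstract

An $n\times n$ matrix of rank $r$ with $s$ nonzero rows and columns is stably determined by $O(rs\log(en/s))$ Gaussian measurements. For small rank, known efficient algorithms need about $\min\{s^2,n\}$. Lee, Wu and Bresler asked whether this gap is inherent.

Assuming the hypergraph planted clique conjecture, we prove that it is, as soon as the rank tends to infinity, however slowly. No polynomial-time algorithm achieves stable recovery from $o(\min\{s^2,n\}/\log n)$ i.i.d. Gaussian measurements. The same proof gives the barrier $n^{d/2}/\log n$ for low-rank tensors of order $d$. Under the ordinary planted clique conjecture, we also show that the restricted isometry property does not suffice for efficient stable recovery, already at constant rank.

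The main idea is to replace the measurement noise, a little at a time, by computationally hidden rank-one signals.

## 1. Introduction

### 1.1 The problem

We identify tensors with vectors and write $\|\cdot\|$ for the Euclidean norm. Let $\mathcal M_d(n,s,r)$ be the set of tensors in $(\mathbb R^n)^{\otimes d}$ that are sums of at most $r$ rank-one tensors and are supported on a set $S_1\times\dots\times S_d$ with all $|S_i|\le s$. For $d=2$ these are the doubly sparse low-rank matrices. For $s=n$ they are the low-rank tensors.

We observe $A\in\mathbb R^{m\times n^d}$, with i.i.d. $\mathcal N(0,1)$ entries, and $b=AX+z$. Following Lee, Wu and Bresler [1], a decoder is **stable** if its output satisfies

$$
\frac{\|\hat X-X\|}{\|X\|}\le C\,\frac{\|z\|}{\|AX\|}\tag{1}
$$

for all nonzero signals $X$ in the class and all $z$, where $C$ is a constant. Our lower bounds apply even if (1) is required only with probability $1/2$ for each fixed pair $(X,z)$.

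### 1.2 Previous results

**Matrices.** Exhaustive search is stable with $m=O(rs\log(en/s))$ [1,2]. Efficient methods that use only sparsity need $O(s^2\log(en/s))$ measurements, and those that use only rank need $O(rn)$. Oymak et al. [3] showed that combining the corresponding norms does essentially no better.

Sparse power factorization is efficient and nearly optimal when the singular vectors have a few dominant entries [1], a condition relaxed in [4]. Specially designed nested measurements also allow efficient recovery [2,5].

The paper [1] ends by asking whether nearly optimal stable recovery is intractable without its peakiness assumption. Foucart, Gribonval, Jacques and Rauhut [2] posed the problem for general rank, and asked whether $m\asymp rs^\gamma\log(en/s)$ is achievable for some $\gamma<2$.

**Tensors.** For fixed rank, $O(n)$ measurements suffice information-theoretically, while efficient methods use about $n^{d/2}$ [6,7]. Lower bounds for tensor regression are known against low-degree polynomials [7] and statistical query algorithms [8].

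**Reductions.** Planted clique assumptions give hardness for sparse PCA, submatrix detection and tensor denoising [9–11]. They also give hardness for mixtures of sparse regressions and sparse phase retrieval at low signal-to-noise ratio [12,13]. Hardness at low signal-to-noise ratio does not address (1), because $\hat X=0$ satisfies (1) once $\|z\|\ge\|AX\|/C$.

To our knowledge, no computational lower bound against arbitrary polynomial-time algorithms was known for stable recovery in either model.

### 1.3 The assumption

The $h$-uniform planted clique problem asks to distinguish two distributions on hypergraphs with $N$ vertices. In the first, each $h$-set is an edge independently with probability $1/2$. In the second, all edges inside a uniformly random $K$-set are then added.

> **Conjecture $\mathrm{HPC}_h$.** No randomized polynomial-time algorithm solves this problem with error probability tending to zero along a sequence with $N\to\infty$ and $K=o(\sqrt N)$.

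**Weak $\mathrm{HPC}_h$** is the same assertion restricted to $K\le N^{1/2-\Omega(1)}$. See [11,14] for the weak form and [12] for the sharp form. $\mathrm{HPC}_2$ is the ordinary planted clique conjecture.

As usual in this literature, algorithms are told the numerical parameters, perform real linear algebra, and can sample from explicit one-dimensional densities.

The **advantage** of a test between two distributions is the absolute difference of its acceptance probabilities. Two sequences of distributions are **indistinguishable** if every polynomial-time test has advantage $o(1)$.

### 1.4 New results

Throughout, $d\ge2$ is fixed and

$$
\ell=\min\{s,\sqrt n\}\to\infty,\qquad s\le n\le\ell^{O(1)}.
$$

**Theorem 1.** Suppose that one of the following holds.

**(a)** $\mathrm{HPC}_{2d+1}$ is true, and $r,m\ge1$ and $\sigma\in(0,1)$ satisfy

$$
\log(1/\sigma)=o(r),\qquad m=o\!\left(\frac{\ell^d}{r^{d+2}\log\ell}\right).
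$$

**(b)** Weak $\mathrm{HPC}_{2d}$ is true, and for a fixed $\varepsilon\in(0,1)$,

$$
m\le\ell^{d-\varepsilon},\qquad r=\lceil\ell^{\varepsilon/(3d)}\rceil,\qquad\sigma=e^{-\sqrt r}.
$$

Then there is an efficiently samplable random $X\in\mathcal M_d(n,s,r)$, with $\|X\|^2=1-\sigma^2$, such that

$$
(A,\ AX+\sigma g)\qquad\text{and}\qquad(A,\ g)
$$

are indistinguishable. Here $A$ and $g$ are standard Gaussian, and $A,g,X$ are independent.

In (a), the noise may be almost exponentially small in the rank. For example, rank $\log^2n$ allows noise smaller than every inverse polynomial.

**Corollary 2.** Assume $\mathrm{HPC}_{2d+1}$, and let $r\to\infty$ arbitrarily slowly. There is no polynomial-time stable decoder for $\mathcal M_d(n,s,r)$ from

$$
m=o(\ell^d/\log\ell)
$$

real or complex Gaussian measurements. Under weak $\mathrm{HPC}_{2d}$, the same conclusion holds for $r\ge\ell^\varepsilon$ and $m\le\ell^{d-\varepsilon}$, for every fixed $\varepsilon\in(0,1)$.

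For slowly growing rank, the bound is tight up to logarithmic factors in both of the following models.

| Signal class | Efficient stable recovery is impossible for | It is known to be possible with |
|---|---|---|
| Doubly sparse low-rank matrices | $m=o(\min\{s^2,n\}/\log n)$ | $O(\min\{s^2\log(en/s),\,rn\})$ |
| Low-rank tensors of order $d$ | $m=o(n^{d/2}/\log n)$ | $O(rn^{d/2})$ for even $d$, by square flattening |

The matrix bound also holds for symmetric matrices. Hence no exponent $\gamma<2$ is achievable by an efficient stable algorithm for all ranks, which answers the question of [2].

The next theorem uses only the ordinary planted clique conjecture and holds at constant rank. Its measurements are slightly correlated.

**Theorem 3.** Assume $\mathrm{HPC}_2$. Fix $\delta\in(0,1/4]$ and $r\ge1$, put $\sigma=(1+\delta)^{-r/2}$, and let $m=o(\ell^2/\log^2\ell)$. There is an efficiently samplable pair $(X,\Sigma)$ with $X\in\mathcal M_2(n,s,r)$ and

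$$
I\preceq\Sigma\preceq(1+\delta)I,\qquad\Sigma X=(1+\delta)X,\qquad X^\top\Sigma X=1-\sigma^2,
$$

such that the following holds. If the rows of $A$ are i.i.d. $\mathcal N(0,\Sigma)$, then $(A,AX+\sigma g)$ is indistinguishable from a standard Gaussian array.

We say that $A$ has the **restricted isometry property** (RIP) with constant $\delta$ on a set if $\big|\|AZ\|^2/m-\|Z\|^2\big|\le\delta\|Z\|^2$ for all $Z$ in that set.

**Corollary 4.** Assume $\mathrm{HPC}_2$. Fix $\delta\in(0,1/4]$ and $C\ge1$, and let $r=\lceil3\delta^{-1}\log(10C)\rceil$. No polynomial-time decoder satisfies (1) on $\mathcal M_2(n,s,r)$ for every $A$ having the RIP with constant $3\delta$ on $\mathcal M_2(n,3s,2r)$. This holds throughout the range

$$
C_\delta\,rs\log(en/s)\le m=o(\ell^2/\log^2\ell),
$$

where $C_\delta$ depends only on $\delta$.

**Scope.** The closing question of [1] is phrased for rank one. We settle its low-rank form, conditionally on the conjectures above, but stable recovery at rank exactly one remains open. For $r=1$, Theorem 1(a) gives hardness whenever the signal-to-noise ratio tends to zero, however slowly.

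We also use the fact that (1) applies at all noise levels. We do not exclude guarantees that apply only when the noise is below the smallest nonzero singular value of $X$.

### 1.5 Idea of the proof

Suppose that pure noise $g$ cannot be distinguished, given $A$, from

$$
\sqrt\rho\,Ax+\sqrt{1-\rho}\,g',
$$

where $x$ is a random sparse rank-one signal and $\rho$ is small. Apply the same substitution to $g'$ with a fresh signal, and repeat. After $r$ steps the signal has rank $r$, and the noise variance is $(1-\rho)^r$.

Two things are needed to make this work. First, the weak regression model must be generated from a planted clique instance with the correct Gaussian design. Conditioning on the label lowers the variance of the design in the unknown direction $x$, and we produce this effect by taking an orthogonal complement. Second, each substitution must have advantage $o(1/r)$, which we obtain from the symmetry of the signal distribution.

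Several ingredients have precedents. The chain of substitutions is a hybrid argument [15], and its geometric weights are those used in superposition coding [16]. Our orthogonal complement step is related to the inverse Wishart reduction of Brennan and Bresler [12]. Amplification by random relabelling is in the spirit of [17].

## 2. Preliminaries

We use two elementary bounds on total variation distance:

$$
\mathrm{TV}\big(\mathcal N(v,I),\mathcal N(v',I)\big)\le\tfrac12\|v-v'\|,\qquad
\mathrm{TV}\big(\mathcal N(0,1),\mathcal N(0,1-\rho)\big)\le\rho.\tag{2}
$$

The first is Pinsker's inequality. For the second, the density of $\mathcal N(0,1)$ is at least $\sqrt{1-\rho}$ times that of $\mathcal N(0,1-\rho)$.

**Isometric embeddings.** Let $J$ be a known linear isometry and $G$ an independent standard Gaussian matrix. The map

$$
A\longmapsto AJ^\top+G(I-JJ^\top)\tag{3}
$$

turns measurements of $X$ into measurements of $JX$. It sends standard Gaussian matrices to standard Gaussian matrices. We may therefore pad signals with zeros, or reshape them, without affecting indistinguishability.

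**Blocks.** Let $k,L\to\infty$ be integers with $L\le k^{O(1)}$, and put

$$
p=Lk^2,\qquad D=p^d.
$$

A **block** is a unit vector $x=k^{-d/2}\mathbf 1_{S_1}\otimes\dots\otimes\mathbf 1_{S_d}\in\mathbb R^D$, where each $S_i\subset[p]$ has size $k$. Let $\pi$ be the uniform distribution on blocks.

**Sample distributions.** We use three laws for a pair $(a,y)\in\mathbb R^D\times\mathbb R$. In each of them $y\sim\mathcal N(0,1)$, and the conditional law of $a$ given $y$ is

$$
\begin{aligned}
\mathsf P_0&:\quad\mathcal N(0,I),\\
\mathsf P_{x,\rho}&:\quad\mathcal N(\sqrt\rho\,yx,\ I-\rho xx^\top),\\
\mathsf Q_{x,\delta}&:\quad\mathcal N(\sqrt\delta\,yx,\ I).
\end{aligned}
$$

Comparing covariances gives equivalent descriptions, in which $g\sim\mathcal N(0,1)$ is independent of $a$:

$$
\mathsf P_{x,\rho}:\quad a\sim\mathcal N(0,I),\qquad y=\sqrt\rho\,\langle a,x\rangle+\sqrt{1-\rho}\,g;\tag{4}
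$$

$$
\mathsf Q_{x,\delta}:\quad a\sim\mathcal N(0,I+\delta xx^\top),\qquad y=\frac{\sqrt\delta}{1+\delta}\langle a,x\rangle+\frac{g}{\sqrt{1+\delta}}.\tag{5}
$$

A superscript $m$ denotes $m$ independent samples, stacked as a matrix and a vector.

## 3. Three transformations

### 3.1 From bits to Gaussians

A **null $h$-array** is an array of independent fair bits indexed by $[p]^h$. A **planted $h$-array** is the same, except that all entries in a set $S_1\times\dots\times S_h$, with $|S_i|=k$, equal one.

**Lemma 5.** Fix $h\ge2$. There are randomized polynomial-time maps

1. from $h$-arrays, with $\gamma=1/(8\sqrt{h\log k})$, and
2. from $(h+1)$-arrays, with $\gamma=\beta/\sqrt L$ for a constant $\beta=\beta(h)>0$,

to real tensors of order $h$, with the following properties. A null array is mapped exactly to a standard Gaussian tensor $W$. A planted array is mapped to within total variation $O(1/k)$ of

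$$
\gamma\,\mathbf 1_{S_1}\otimes\dots\otimes\mathbf 1_{S_h}+W.
$$

Part 1 is the standard construction of [10]. Part 2 avoids its logarithmic loss, which is what lets the rank grow arbitrarily slowly.

*Proof.* Let $\varphi$ be the standard normal density, and let $\nu\le2\varphi$ be a probability density. Independently replace each one in the array by a sample from $\nu$, and each zero by a sample from $2\varphi-\nu$. Fair bits become exactly standard normal, and planted entries have density $\nu$.

*Part 1.* Take $\nu$ to be $\mathcal N(\gamma,1)$ conditioned on $(-\infty,1/(2\gamma)]$. For large $k$, the discarded mass is at most $e^{-1/(32\gamma^2)}=k^{-2h}$. Also

$$
\nu/\varphi\le e^{1/2}/(1-k^{-2h})\le2.
$$

There are $k^h$ planted entries, so the total error is at most $k^{-h}$.

*Part 2.* The Gram matrix $\big(\int_{-1}^1t^{i+j}\varphi(t)\,dt\big)_{0\le i,j\le h+1}$ is invertible. Hence there is a polynomial $\psi$ of degree at most $h+1$ such that, for $g\sim\mathcal N(0,1)$,

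$$
\int_{-1}^1t^j\psi(t)\varphi(t)\,dt=\mathbb E(\beta+g)^j-\mathbb Eg^j\qquad(0\le j\le h+1).
$$

Its coefficients are $O(\beta)$ as $\beta\to0$. Fix $\beta$ small enough that $|\psi|\le1$ on $[-1,1]$, and put $\nu=(1+\psi\mathbf 1_{[-1,1]})\varphi$. Then $\nu\le2\varphi$ is a probability density whose first $h+1$ moments equal those of $\mathcal N(\beta,1)$.

After replacing the bits, sum over the last index and divide by $\sqrt p$. The resulting entries are independent. Those outside $S_1\times\dots\times S_h$ are exactly standard normal, as are all entries in the null case. Before normalization, each remaining entry is a sum of $k$ samples from $\nu$ and an independent $\mathcal N(0,p-k)$ variable.

Let $f$ be the density of this last variable. Since $p-k\ge k^2$, Taylor's formula in $L^1$ gives

$$
\Big\|f(\cdot-t)-\sum_{j=0}^{h+1}\frac{(-t)^j}{j!}f^{(j)}\Big\|_1\le|t|^{h+2}\|f^{(h+2)}\|_1=O\big(|t|^{h+2}k^{-h-2}\big).
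$$

Because the moments match, replacing one sample from $\nu$ by one from $\mathcal N(\beta,1)$ changes the law of the sum by $O(k^{-h-2})$ in total variation. There are $k^{h+1}$ replacements in all, so the total error is $O(1/k)$. Afterwards each planted entry has law $\mathcal N(\beta k/\sqrt p,1)=\mathcal N(\gamma,1)$. ∎

### 3.2 From a positive spike to a negative spike

**Lemma 6.** Let $1\le M<D$. There is a randomized polynomial-time map from $D\times(D-M)$ matrices $F$ to $M\times D$ matrices $B$ with the following property. Suppose the columns of $F$ are i.i.d. $\mathcal N(0,I+\theta xx^\top)$, where $\|x\|=1$ and $\theta\ge0$. Put $\rho=\theta/(1+\theta)$. Then $B$ is within total variation $\theta M/\sqrt D$ of a matrix with i.i.d. $\mathcal N(0,I-\rho xx^\top)$ rows.

In particular, $B$ is exactly standard Gaussian when $\theta=0$.

*Proof.* Let $V$ be the orthogonal complement of the column space of $F$. Let the rows of $O$ form a uniformly random orthonormal basis of $V$, and let $G$ be an independent standard Gaussian $M\times D$ matrix. Output

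$$
B=(GG^\top)^{1/2}O.
$$

The two factors in the polar decomposition of a standard Gaussian matrix are independent, and the second is uniformly distributed. Therefore the law $\Gamma_V$ of $B$ given $V$ is the law of a standard Gaussian matrix conditioned to have row space $V$.

Put $\Lambda=I+\theta xx^\top$, so that $\Lambda^{-1}=I-\rho xx^\top$. The target matrix is $B^*=G'\Lambda^{-1/2}$, with $G'$ standard Gaussian.

*The row spaces have the same law.* The column space of $F$ is $\Lambda^{1/2}E$ for a uniformly random subspace $E$ of dimension $D-M$. Hence $V=\Lambda^{-1/2}E^\perp$, which has the law of the row space of $B^*$.

*The conditional laws are close.* The density of $B^*$ relative to the standard Gaussian law is proportional to $\exp(-\theta\|Bx\|^2/2)$. Let $P_V$ be the orthogonal projection onto $V$, and put $t=\theta\|P_Vx\|^2$. Under $\Gamma_V$,

$$
\theta\|Bx\|^2=\theta\|G^\top Ox\|^2=t\zeta,\qquad\zeta\sim\chi_D^2.
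$$

Since $\mathbb Ee^{-t\zeta/2}=(1+t)^{-D/2}$, the conditional law $\Gamma_V^*$ of $B^*$ has density $(1+t)^{D/2}e^{-t\zeta/2}$ relative to $\Gamma_V$. Thus

$$
\mathrm{KL}(\Gamma_V\,\|\,\Gamma_V^*)=\frac D2\big(t-\log(1+t)\big)\le\frac{Dt^2}{4}.
$$

Pinsker's inequality gives $\mathrm{TV}(\Gamma_V,\Gamma_V^*)\le t\sqrt D$.

Finally, the density of $V$ relative to the uniform law is proportional to $(1+t)^{-D/2}$, which decreases in $t$. So $\mathbb Et$ is at most its value for a uniform subspace, namely $\theta M/D$. Averaging over $V$ proves the lemma. ∎

### 3.3 Adding labels

**Lemma 7.** Let $\rho\in(0,1)$ and $\lambda^2\ge2\rho M$. There is a randomized polynomial-time map from independent inputs $Y\in\mathbb R^D$ and $B\in\mathbb R^{M\times D}$ to a pair $(A,y)$ such that, for every unit vector $x$:

1. If $Y$ and $B$ are standard Gaussian, then $(A,y)\sim\mathsf P_0^M$.
2. If $Y\sim\mathcal N(\lambda x,I)$ and $B$ is standard Gaussian, then $(A,y)$ is within total variation $2/M$ of $\mathsf Q_{x,\rho}^M$.
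3. If $Y\sim\mathcal N(\lambda x,I)$ and the rows of $B$ are i.i.d. $\mathcal N(0,I-\rho xx^\top)$, then $(A,y)$ is within total variation $2/M+\rho$ of $\mathsf P_{x,\rho}^M$.

*Proof.* Draw $y\sim\mathcal N(0,I_M)$ and $g\sim\mathcal N(0,I_D)$. Put $u=y/\|y\|$ and $\kappa=\min\{1,\rho\|y\|^2/\lambda^2\}$, and set

$$
A=(I-uu^\top)B+u\big(\sqrt\kappa\,Y+\sqrt{1-\kappa}\,g\big)^\top.
$$

In case 1, $A$ is standard Gaussian conditionally on every $y$.

In the other cases, Chebyshev's inequality gives $\|y\|^2\le2M$ except with probability $2/M$. Fix such a $y$. Then $A^\top u\sim\mathcal N(\sqrt\rho\,\|y\|x,I)$, independently of $(I-uu^\top)A=(I-uu^\top)B$.

Given $y$, the target matrix has the law of $A^*=\sqrt\rho\,yx^\top+B$. The rows of $B$ are i.i.d. centered Gaussian vectors, so $(I-uu^\top)A^*=(I-uu^\top)B$ is independent of $(A^*)^\top u$. It therefore suffices to compare $(A^*)^\top u$ with $A^\top u$.

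In case 2 their laws agree. In case 3 they differ only in the variance along $x$, which is $1-\rho$ instead of $1$. Now apply (2). ∎

## 4. A weak rank-one signal is hidden

**Proposition 8.** Consider any of the following settings.

- **(A)** $\mathrm{HPC}_{2d+1}$ holds, $M=\lfloor k^d/2\rfloor$, and $\mathsf D_x=\mathsf P_{x,\rho}$ for a certain $\rho\asymp L^{-d-1}$.
- **(B)** Weak $\mathrm{HPC}_{2d}$ holds, $L\ge k^{\Omega(1)}$, $M=\lfloor k^d/2\rfloor$, and $\mathsf D_x=\mathsf P_{x,\rho}$ for a certain $\rho\asymp L^{-d}/\log k$.
- **(C)** $\mathrm{HPC}_2$ holds, $d=2$, $M=\lfloor k^2/(256\log k)\rfloor$, and $\mathsf D_x=\mathsf Q_{x,\delta}$ with $\delta\in(0,1)$.

If $m,r\ge1$ satisfy $mr^2\log k=o(M)$, then every polynomial-time test has advantage $o(1/r)$ between $\mathbb E_{x\sim\pi}\mathsf D_x^m$ and $\mathsf P_0^m$.

*Proof.*

**Step 1: turning an array into $M$ samples.** We construct a map that sends a null array exactly to $\mathsf P_0^M$. It sends a planted array to within total variation $o(1)$ of $\mathsf D_x^M$, where $x$ is the block given by the first $d$ planted sets.

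In setting (C), Lemma 5(1) with $h=2$ gives $Y\sim\mathcal N(\lambda x,I)$ up to error $o(1)$, where $\lambda^2=\gamma^2k^2\ge2M$. Apply Lemma 7 with parameter $\delta$ and a fresh standard Gaussian $B$.

In settings (A) and (B), apply Lemma 5 with $h=2d$, using part 2 for (A) and part 1 for (B). Flatten the output to a $D\times D$ matrix. In the planted case, up to error $o(1)$, this matrix is

$$
Z=\mu\,xw^\top+W,\qquad\mu=\gamma k^d,
$$

where $x$ and $w$ are blocks. Let $e=D^{-1/2}\mathbf 1$, and define the known quantities

$$
\alpha=\langle w,e\rangle^2=\frac{k^d}{D},\qquad
\lambda=\mu\sqrt\alpha,\qquad
\theta=\frac{\mu^2(1-\alpha)}{D-1},\qquad
\rho=\frac\theta{1+\theta}.
$$

Since $1/D\le\alpha=o(1)$,

$$
\rho\le\theta\le\frac{\mu^2}{D}=\gamma^2L^{-d}=o(1),\qquad\rho\sim\gamma^2L^{-d}.
$$

This gives the stated orders of $\rho$. It also gives $\lambda^2=(\mu^2/D)k^d\ge2\rho M$.

Put $Y=Ze\sim\mathcal N(\lambda x,I)$. Let the columns of $U$ be a uniformly random orthonormal basis of $e^\perp$. Then

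$$
ZU=\sqrt{\theta(D-1)}\;x\omega^\top+W',
$$

where $\omega$ is uniform on the unit sphere of $\mathbb R^{D-1}$, $W'$ is standard Gaussian, and $\omega,W',Y$ are independent.

If $\sqrt{D-1}$ were replaced by an independent variable $\chi$ with $\chi^2\sim\chi^2_{D-1}$, the columns would be i.i.d. $\mathcal N(0,I+\theta xx^\top)$. By (2), the total variation cost of this replacement is at most

$$
\frac{\sqrt\theta}{2}\,\mathbb E\big|\chi-\sqrt{D-1}\big|
\le\frac{\sqrt\theta}{2}\cdot\frac{\mathbb E|\chi^2-(D-1)|}{\sqrt{D-1}}\le\sqrt\theta.
$$

Apply Lemma 6 to the first $D-M$ columns of $ZU$ to obtain $B$. Then apply Lemma 7 to $(Y,B)$. Since $M\le\sqrt D$, the total error is at most

$$
O(1/k)+\sqrt\theta+\theta+\rho+2/M=o(1).
$$

For a null array, every step is exact.

**Step 2: amplifying the advantage.** Suppose a test $T$ has advantage at least $\eta/r$ along a subsequence, for a constant $\eta>0$. After passing to a further subsequence and possibly complementing $T$, we may assume that it accepts more often in the planted case.

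Split the $M$ samples into $R=\lfloor M/m\rfloor$ batches of size $m$. In each batch, permute the indices of each of the $d$ modes uniformly at random, using independent permutations for different batches.

If the samples come from $\mathsf D_x^M$ for any fixed block $x$, the batches are now i.i.d. with law $\mathbb E_{x'\sim\pi}\mathsf D_{x'}^m$. If they come from $\mathsf P_0^M$, the batches are i.i.d. with law $\mathsf P_0^m$.

Generate $R$ further batches from $\mathsf P_0^m$, and accept if

$$
\frac1R\sum_{i=1}^R\Big(T(\text{batch }i)-T(\text{fresh batch }i)\Big)\ge\frac\eta{2r}.
$$

By Hoeffding's inequality, both error probabilities are at most $\exp(-R\eta^2/(8r^2))=k^{-\omega(1)}$. Combined with Step 1, this gives a test that accepts a null array with probability $k^{-\omega(1)}$, and any planted array with probability $1-o(1)$.

**Step 3: from hypergraphs to arrays.** Let $h$ now denote $2d+1$, $2d$ or $2$ in settings (A), (B) or (C), respectively. Take an $h$-uniform planted clique instance with $N=hp$ and $K=hk$. We have $K^2/N=h/L\to0$. In setting (B) we also have $K\le N^{1/2-\Omega(1)}$.

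Partition the vertices at random into $h$ ordered classes of size $p$. The edges with one vertex in each class form an $h$-array. Without a planted clique, this is a null array. If each class contains exactly $k$ clique vertices, it is a planted array. Call such a partition balanced.

The probability that the clique has $k_1,\dots,k_h$ vertices in the respective classes is proportional to $\prod_i\binom p{k_i}$. By log-concavity, this is largest when all $k_i=k$. So a partition is balanced with probability at least $(K+1)^{-h}$.

Run the array test on $(K+1)^{h+1}$ independent partitions, and accept if any run accepts. Without a clique, a union bound shows that we accept with probability $o(1)$. With a clique, some partition is balanced with probability $1-o(1)$. The first balanced partition is determined independently of the random edges, so its run accepts with probability $1-o(1)$.

This contradicts the assumed conjecture. ∎

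## 5. Replacing noise by signal

### Proof of Theorem 1

**Parameters.** Put

$$
\tau_j=\sigma^{j/r}\quad(0\le j\le r),\qquad c_j=\sqrt{\tau_{j-1}^2-\tau_j^2}\quad(1\le j\le r).
$$

Then

$$
\rho_*:=\max_j\frac{c_j^2}{\tau_{j-1}^2}=1-\sigma^{2/r}\le\frac{2\log(1/\sigma)}r.
$$

In case (a), $\rho_*\to0$. Choose $L\to\infty$, with $L\le\log\ell$, so slowly that

$$
\rho_*L^{d+1}\to0,\qquad mr^{d+2}L^{d/2}\log\ell=o(\ell^d).\tag{6}
$$

In case (b), take $L=\lfloor r^{1/(4d)}\rfloor$. Then $\rho_*L^d\log\ell\le2r^{-1/4}\log\ell\to0$. The second condition of (6) also holds, because $d+2+1/8<3d$.

In both cases set $k=\lfloor\ell/(r\sqrt L)\rfloor$. Then $k\ge\ell^{\Omega(1)}$, and

$$
rk\le s,\qquad rp=rLk^2\le n,\qquad mr^2\log k=o(k^d).
$$

Thus Proposition 8 applies, in setting (A) or (B), and its value of $\rho$ is eventually at least $\rho_*$.

**The hybrids.** Let $x_1,\dots,x_r$ be independent samples from $\pi$, and let $A_1,\dots,A_r$ be independent standard Gaussian $m\times D$ matrices. For $0\le j\le r$, let $H_j$ be the law of

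$$
\Big(A_1,\dots,A_r,\ \ b=\sum_{i\le j}c_iA_ix_i+\tau_jg\Big).
$$

We show that $H_0$ and $H_r$ are indistinguishable. Let $T$ be a polynomial-time test between them.

Given a challenge $(A',y)$, choose $j\in\{1,\dots,r\}$ uniformly and set $A_j=A'$. Generate the other matrices, the blocks $x_1,\dots,x_{j-1}$, and a standard Gaussian vector $g'$. Run $T$ with

$$
b=\sum_{i<j}c_iA_ix_i+\frac{c_j}{\sqrt\rho}\,y+\sqrt{\tau_{j-1}^2-\frac{c_j^2}\rho}\;g'.
$$

The square root is real because $\rho\ge\rho_*$.

If the challenge has law $\mathsf P_0^m$, the last two terms together are independent noise of variance $\tau_{j-1}^2$. So $T$ receives a sample from $H_{j-1}$.

If the challenge has law $\mathbb E_{x\sim\pi}\mathsf P_{x,\rho}^m$, then by (4) those terms equal $c_jA_jx$ plus independent noise of variance

$$
\frac{c_j^2(1-\rho)}\rho+\tau_{j-1}^2-\frac{c_j^2}\rho=\tau_j^2.
$$

So $T$ receives a sample from $H_j$.

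Our advantage on the challenge is therefore

$$
\Big|\frac1r\sum_{j=1}^r\big(\mathbb E_{H_j}T-\mathbb E_{H_{j-1}}T\big)\Big|=\frac1r\big|\mathbb E_{H_r}T-\mathbb E_{H_0}T\big|.
$$

By Proposition 8 this is $o(1/r)$. Hence $T$ has advantage $o(1)$.

**The signal.** Place $c_1x_1,\dots,c_rx_r$ in $r$ disjoint diagonal cubes of side $p$ inside $[n]^d$, and call the resulting tensor $X$. Then $X\in\mathcal M_d(n,s,r)$ and $\|X\|^2=\sum_jc_j^2=1-\sigma^2$. The embedding (3) sends $H_r$ to the law of $(A,AX+\sigma g)$, and $H_0$ to the law of $(A,g)$. ∎

**Remark.** In case (a), the only property of the decreasing sequence $1=\tau_0>\dots>\tau_r=\sigma$ that we used was $\rho_*\to0$. If $r\sigma^2\to\infty$, we may take all $c_j$ equal. Thus the first assertion of Corollary 2 holds even for matrices whose nonzero singular values are all equal.

### Proof of Theorem 3

Choose $L\to\infty$ so slowly that $L\le\log\ell$ and $mL\log^2\ell=o(\ell^2)$. Put $k=\lfloor\ell/(r\sqrt L)\rfloor$. Since $r$ is constant, Proposition 8(C) applies. Define

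$$
\tau_j=(1+\delta)^{-j/2},\qquad c_j=\tau_{j-1}\frac{\sqrt\delta}{1+\delta}.
$$

Define $H_j$ as before, except that for $i\le j$ the rows of $A_i$ have covariance $I+\delta x_ix_i^\top$.

Given a challenge $(A',y)$ and a uniform index $j$, set $A_j=A'$ and generate the other matrices as in $H_{j-1}$. Put

$$
b=\sum_{i<j}c_iA_ix_i+\tau_{j-1}y.
$$

A null challenge gives $H_{j-1}$. By (5), a planted challenge gives $H_j$. The same telescoping sum shows that $H_0$ and $H_r$ are indistinguishable.

Let $X_j$ be the block $x_j$ placed in the $j$th diagonal square. After the embedding (3), the signal and covariance are

$$
X=\sum_jc_jX_j,\qquad\Sigma=I+\delta\sum_jX_jX_j^\top,\tag{7}
$$

where the $X_j$ are regarded as vectors. They are orthonormal, and $(1+\delta)c_j^2=\tau_{j-1}^2-\tau_j^2$. The three stated properties of $(X,\Sigma)$ follow. ∎

## 6. Consequences for recovery

**Lemma 9.** In the setting of Theorem 1 or Theorem 3, suppose $\sigma\le1/2$. If a polynomial-time algorithm computes a unit vector $v$ from $(A,AX+\sigma g)$, then $\langle v,X\rangle\to0$ in probability.

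*Proof.* Otherwise, after possibly replacing $v$ by $-v$, there is $\eta\in(0,1)$ such that $\langle v,X\rangle\ge\eta$ with probability at least $\eta$ along a subsequence.

Take $m'=\lceil64/\eta^3\rceil$ additional samples $(a_i,b_i)$. The proofs of both theorems apply unchanged to $m+m'$ samples, with the same signal distribution. Compute $v$ from the first $m$ samples, and accept if

$$
\frac1{m'}\sum_{i=1}^{m'}b_i\langle a_i,v\rangle\ge\frac\eta2.
$$

Condition on $v$ and on the hidden parameters. The statistic has variance at most $4/m'$. Its mean is zero in the null case and $v^\top\Sigma X$ in the planted case, where $\Sigma=I$ for Theorem 1. The latter mean is at least $\eta$ whenever $\langle v,X\rangle\ge\eta$.

By Chebyshev's inequality, a deviation of $\eta/2$ has probability at most $\eta/4$. The advantage is therefore at least $\eta(1-\eta/4)-\eta/4\ge\eta/2$, a contradiction. ∎

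**Proof of Corollary 2.** Decreasing $r$ only shrinks the signal class. We may therefore assume that $r\to\infty$ so slowly that $mr^{d+2}\log\ell=o(\ell^d)$. Apply Theorem 1(a) with $\sigma=e^{-\sqrt r}$. Under the weak conjecture, use Theorem 1(b) with $\varepsilon/2$ instead.

For $z=\sigma g$, we have $\|z\|/\|AX\|\to0$ in probability. A stable decoder would therefore have relative error $o(1)$ with probability at least $1/2-o(1)$. Normalizing its output contradicts Lemma 9.

For complex measurements, combine $2m$ real measurements in pairs, as real and imaginary parts. Run the complex decoder and take the real part of its output. ∎

**Proof of Corollary 4.** Use the instance (7), and write $A=G\Sigma^{1/2}$ with $G$ standard Gaussian.

We use the known fact that $G$ has the RIP with constant $\delta$ on $\mathcal M_2(n,4s,3r)$, with probability $1-o(1)$, when $m\ge C_\delta rs\log(en/s)$ [1,2].

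If $Z\in\mathcal M_2(n,3s,2r)$, then $\Sigma^{1/2}Z-Z$ is a linear combination of $X_1,\dots,X_r$. Hence $\Sigma^{1/2}Z\in\mathcal M_2(n,4s,3r)$, and

$$
(1-\delta)\|Z\|^2\le\|AZ\|^2/m\le(1+\delta)^2\|Z\|^2.
$$

So $A$ has the RIP with constant $3\delta$ on $\mathcal M_2(n,3s,2r)$.

The choice of $r$ gives $\sigma\le1/(10C)$. Also $\|\sigma g\|/\|AX\|\to\sigma/\sqrt{1-\sigma^2}$ in probability. The assumed decoder would have relative error at most $1/2$ with probability bounded away from zero, contradicting Lemma 9. ∎

We record three further consequences.

**Symmetric matrices.** The map

$$
X\mapsto\frac1{\sqrt2}\begin{pmatrix}0&X\\X^\top&0\end{pmatrix}
$$

is an isometry that doubles the dimension, sparsity and rank. By (3), the matrix lower bound holds in the symmetric model of [2].

**Row-sparse matrices.** Take $d=3$ and $s=\lfloor\sqrt n\rfloor$, and merge the first two modes. The signal becomes an $n^2\times n$ matrix of rank at most $r$, with at most $n$ nonzero rows. Under $\mathrm{HPC}_7$, and for any $r\to\infty$, efficient stable recovery is impossible from $o(n^{3/2}/\log n)$ measurements. Exhaustive search needs only $O(rn\log n)$. Thus both sparsity models of [1] have a polynomial gap.

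**Noiseless data of finite precision.** Suppose the entries of $AX$ are rounded to multiples of $2^{-q}$, where $q\ge1$. Adding $\sigma g$ changes some rounded entry with probability $O(m2^q\sigma)$. Take $\sigma=2^{-q}\ell^{-d}$, so that this probability is $o(1)$. Theorem 1(a) and Lemma 9 then show that no efficient algorithm correlates with $X$ from the rounded noiseless data, provided that $r=\omega(q+\log\ell)$ and $m=o(\ell^d/(r^{d+2}\log\ell))$.
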